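\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ep}{\epsilon}
\newcommand{\g}{\gamma}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title{The Bandwidth Theorem for hypergraphs,\\ and with polynomial bounds for graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Bandwidth Theorem says that the degree condition of the P\'osa--Seymour Conjecture, increased by $\g n$, forces every spanning $r$-colorable graph with maximum degree $\Delta$ and bandwidth at most $\beta n$. It was proved with the Regularity and Blow-up Lemmas, and so $1/\beta$ is of tower type. For hypergraphs, Lang and Sanhueza-Matamala obtained a version that reaches bandwidth $(\log\log n)^{c}$. Here we prove the Bandwidth Theorem for hypergraphs with linear bandwidth, under every minimum degree condition that admits a Hamilton framework. For graphs we show that one can take $\beta=\g^{C\Delta}$ for all $n$, where $C$ depends only on $r$; this is best possible up to the value of $C$. Both results follow from one embedding theorem, whose proof uses no form of regularity.
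\end{abstract}

\section{Introduction}

The $j$th \emph{power} of a cycle is the graph in which two vertices are adjacent when their distance along the cycle is at most $j$. P\'osa (for $r=3$) and Seymour (for all $r$) proposed the following extension of Dirac's Theorem.

\begin{conjecture}\label{con:PS}
Every graph $G$ on $n\ge 3$ vertices with $\delta(G)\ge(1-\frac1r)n$ contains the $(r-1)$th power of a hamiltonian cycle.
\end{conjecture}

Koml\'os, S\'ark\"ozy and Szemer\'edi \cite{KSS} proved this for $n\ge n_0(r)$ with the Regularity and Blow-up Lemmas, which make $n_0$ enormous. For $r=3$, Levitt, S\'ark\"ozy and Szemer\'edi \cite{LSS} found a proof without these lemmas, and Ch\^au, DeBiasio and Kierstead \cite{CDK} brought $n_0$ down to $2\times10^8$. The main device of \cite{CDK} is a \emph{special reservoir}, a random set that is required to behave well only on polynomially many sets that can be anticipated. Its authors suggested that regularity could be removed from other embedding problems as well.

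The natural test of this program is the following theorem, conjectured by Bollob\'as and Koml\'os. The \emph{bandwidth} of a graph or hypergraph is the least $b$ for which its vertices can be labeled $1,\dots,n$ so that the labels in any edge differ by at most $b$.

\begin{thm}[B\"ottcher, Schacht and Taraz \cite{BST}]\label{thm:BST}
For all $r,\Delta$ and $\g>0$ there exist $\beta>0$ and $n_0$ such that every graph $G$ on $n\ge n_0$ vertices with $\delta(G)\ge(1-\frac1r+\g)n$ contains every $r$-colorable graph on $n$ vertices with maximum degree at most $\Delta$ and bandwidth at most $\beta n$.
\end{thm}

This theorem leaves two basic questions. The first is how large $\beta$ can be. The proof gives a tower-type bound on $1/\beta$, while Abbasi \cite{Ab}, answering a question of Szemer\'edi, showed that $\beta\le4\g$ when $\Delta$ is large. The bound on the maximum degree has been relaxed for arrangeable graphs \cite{BTW}, and by Lee \cite{L1} for almost spanning degenerate graphs of bandwidth $n^{1-\ep}$. Very recently Wang and Wei \cite{WW} found, without regularity, spanning blow-ups of powers of cycles with parts of size $c(r,\g)\log n$. In all these embedding results $\g$ is a constant.

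The second question is whether the theorem holds for $k$-uniform hypergraphs ($k$-graphs). Here the role of Dirac's Theorem is played by the next result. A cycle is \emph{tight} if every $k$ consecutive vertices form an edge.

\begin{thm}[R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}]\label{thm:RRS}
For all $k$ and $\g>0$, and all large $n$, every $k$-graph on $n$ vertices in which each $(k-1)$-set lies in at least $(\frac12+\g)n$ edges has a tight hamiltonian cycle.
\end{thm}

Lang and Sanhueza-Matamala \cite{LS} isolated the structure behind such results, which they call a \emph{Hamilton framework}. They showed that a degree condition admitting such a framework forces all spanning blow-ups of the corresponding cycles with parts of size at most $(\log\log n)^c$. As far as we know, no hypergraph version with linear bandwidth has been proved, even under the hypothesis of Theorem~\ref{thm:RRS}.

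Here we answer both questions. We were influenced by the reservoirs of \cite{CDK}, the sampling arguments of \cite{LS}, and Lee's use of dependent random choice \cite{L1,L2}. For recent progress on the related non-spanning embedding problems of Ramsey theory, see \cite{CL,DS}. The results and the plan of the proof are given in the next section.

\subsubsection*{Notation}

Two vertices of a hypergraph $H$ are \emph{neighbors} if they lie in a common edge; distance and components refer to this relation. We write $\Delta(H)$ for the largest number of edges containing one vertex, and $\delta_d(H)$ for the smallest number of edges containing a $d$-set. We call $H$ \emph{$r$-partite} if its vertices can be colored from $[r]$ so that neighbors get different colors. If $H$ has $n$ vertices, it is \emph{$\beta$-separable} if we can delete at most $\beta n$ vertices from its neighbor graph so that every remaining component has at most $\beta n$ vertices. For a $k$-graph $G$ and $r\ge k$, the $r$-graph $K_r(G)$ consists of the $r$-cliques of $G$.

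A \emph{walk} in an $r$-graph is a sequence of vertices in which every $r$ consecutive terms form an edge; a \emph{closed walk} is a cyclic sequence with this property. \emph{Tight components} are the components of the graph on the edge set in which two edges are adjacent when they share $r-1$ vertices. A \emph{perfect fractional matching} is a nonnegative weighting of the edges with total weight $1$ at every vertex. The average of $f$ over $U$ is $\avg_Uf$.

\section{Main theorems and proof strategy}

We begin with the degree conditions that admit a Hamilton framework, following \cite{LS}.

\begin{defn}\label{def:frame}
Let $1\le d<k\le r$. A number $\delta$ is \emph{$(d,k,r)$-sufficient} if the following holds for every $\g>0$ and all large $s$. To each $k$-graph $J$ on $s$ vertices with $\delta_d(J)\ge(\delta+\g)\binom{s-d}{k-d}$ one can assign a spanning subgraph $\cF(J)\subseteq K_r(J)$ so that:
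\begin{enumerate}
\item[(F1)] $\cF(J)$ has exactly one tight component;
\item[(F2)] $\cF(J)$ has a perfect fractional matching;
\item[(F3)] $\cF(J)$ has a closed walk whose length is $1$ modulo $r$;
\item[(F4)] if two such $k$-graphs $J,J'$ are each obtained by deleting a vertex from the same $k$-graph $J^+$, then $\cF(J)$ and $\cF(J')$ lie in one tight component of $K_r(J^+)$.
\end{enumerate}
\end{defn}

These are our two main results. Neither needs a separate assumption on $n$.

\begin{thm}[Hypergraph Case]\label{thm:hyper}
Let $\delta$ be $(d,k,r)$-sufficient and let $\g>0$. There exists $C$ such that the following holds for all $n$ and $\Delta\ge2$, with $\beta:=\exp(-\Delta^C)$. Let $G$ and $H$ be $k$-graphs on $n$ vertices such that $\delta_d(G)\ge(\delta+\g)\binom{n-d}{k-d}$, $H$ is $r$-partite and $\Delta(H)\le\Delta$. If $H$ has bandwidth at most $\beta n$, or is $\beta$-separable, then $G$ contains $H$.
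\end{thm}

\begin{thm}[Graph Case]\label{thm:graph}
For every $r\ge2$ there exists $C$ such that the following holds for all $n$, $\Delta\ge2$ and $\g>0$, with $\beta:=\g^{C\Delta}$. Let $G$ and $H$ be graphs on $n$ vertices such that $\delta(G)\ge(1-\frac1r+\g)n$, $\chi(H)\le r$ and $\Delta(H)\le\Delta$. If $H$ has bandwidth at most $\beta n$, or is $\beta$-separable, then $G$ contains $H$.
\end{thm}

In particular we obtain the Bandwidth Theorem that corresponds to Theorem~\ref{thm:RRS}.

\begin{cor}
For all $k,\Delta\ge2$ and $\g>0$ there exists $\beta>0$ such that every $k$-graph $G$ on $n$ vertices with $\delta_{k-1}(G)\ge(\frac12+\g)n$ contains every $k$-partite $k$-graph on $n$ vertices with maximum degree at most $\Delta$ and bandwidth at most $\beta n$.
\end{cor}
\begin{proof}
We check that $\frac12$ is $(k-1,k,k)$-sufficient, with $\cF(J):=J$. Given distinct edges $e,e'$, choose $(k-1)$-sets $A\subseteq e$ and $A'\subseteq e'$ containing $e\cap e'$. Some vertex extends both to edges, and these edges share more vertices than $e$ and $e'$ do. This gives (F1) by induction. Theorem~\ref{thm:RRS} gives (F2), and it gives (F3) after we delete fewer than $k$ vertices. In (F4), $J$ and $J'$ have a common edge.
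\end{proof}

Lang and Sanhueza-Matamala \cite{LS}, building on \cite{LS0,LSV}, also provide frameworks showing that $\frac59$ is $(k-2,k,k)$-sufficient and $\frac58$ is $(k-3,k,k)$-sufficient. So Theorem~\ref{thm:hyper} applies with these values, which cannot be lowered even for tight cycles \cite{HZ}. Since $\Delta$ may grow with $n$, the theorem also yields spanning blow-ups of $r$-partite tight cycles and their powers with parts of size $(\log n)^c$.

In Theorem~\ref{thm:graph} we may let $\g$ be a negative power of $n$. For example, planar graphs are $4$-colorable and $O(n^{-1/3})$-separable \cite{LT}. So for an absolute $c>0$ and large $n$, minimum degree $\frac34n+n^{1-c/\Delta}$ forces every spanning planar graph of maximum degree $\Delta$.

The exponent in Theorem~\ref{thm:graph} must be linear in $\Delta$. To see this, fix $j\ge2$, let $n$ be large and set $\g:=n^{-1/j}$. By \cite[Proposition 1.4]{WW}, there is a graph $G$ with $\delta(G)\ge(1-\frac1r+\g)n$ that has no spanning blow-up of the $(r-1)$th power of a cycle with all parts larger than $C'j$, where $C'=C'(r)$. Some such blow-up is $r$-colorable and has maximum degree $O_r(j)$ and bandwidth $O_r(j)\le\g^{j/2}n$.

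It suffices to prove both theorems for separable $H$. Indeed, if $H$ has bandwidth $b\ge1$, cut the labeling into intervals of length $\lceil\sqrt{bn}\rceil$ and delete the last $b$ vertices of each full interval. This shows that $H$ is $2\sqrt{b/n}$-separable, and we adjust $C$.

\subsection{Chains and the Embedding Theorem}

Fix integers $r,s\ge2$ and $M\ge1$, and a multiple $p\ge3r$ of $r$. Let $\cG$ be an $r$-graph on an $n$-set $V$; in the applications $\cG=K_r(G)$. A \emph{weight} is a measure on $V$ of total mass at most $1$. Let $\mu$ be the uniform probability measure, and for $T\subseteq V$ let $\mu_T$ be the weight $\mu_T(A):=|A\cap T|/n$.

\begin{defn}
A \emph{cluster} is an element of $V^M$. A sequence of at least $r$ clusters is a \emph{chain} if every choice of one entry from each cluster is a walk in $\cG$. A \emph{base} is a chain with exactly $r$ clusters.

Given weights $\lambda_1,\dots,\lambda_r$, the \emph{weight at position} $i\in[p]$ is $\mu_i:=\mu$ if $i\le p-r$, and $\mu_i:=\lambda_{i-p+r}$ otherwise. For a base $W=(W_1,\dots,W_r)$, let $\ext(W;\lambda_1,\dots,\lambda_r)$ be the measure, under $\prod_{i>r}\mu_i^M$, of the set of $(W_{r+1},\dots,W_p)$ for which $(W_1,\dots,W_p)$ is a chain.
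\end{defn}

We shall need the set of unused vertices to resemble $V$. For $\cB\subseteq V^s$, $v\in V$ and nonempty $U\subseteq V$, let $x_v(U)$ be the proportion of $u\in U^{s-1}$ with $(v,u)\in\cB$. Given $\alpha>0$, call $v$ \emph{spoiled} for $U$ if $x_v(U)>x_v(V)+\alpha$.

\begin{defn}\label{def:vers}
A base $W$ is \emph{$(\alpha,\xi,\theta)$-versatile} if there exists $\cB\subseteq V^s$ such that:
\begin{enumerate}
\item[(V1)] $\ext(W;\mu,\dots,\mu,\nu)\ge\alpha^M$ for every probability measure $\nu$ on $V$.
\item[(V2)] Suppose $|U|\ge\xi n$ and at most $\xi|U|$ vertices are spoiled for $U$. Then for every $f:U\to[-1,1]$ and all $c_1,\dots,c_r\ge0$ with sum $1$, there exist $T_1,\dots,T_r\subseteq U$ such that
\[
\sum_{i}c_i\min_{T_i}f\ge\avg_Uf-10\xi\quad\text{and}\quad\ext(W;\mu_{T_1},\dots,\mu_{T_r})\ge\theta^M.
\]
\end{enumerate}
\end{defn}

Roughly, (V1) says that chains from $W$ reach every vertex, and (V2) is the dual form of the statement that the edges they reach have an almost perfect fractional matching in $U$.

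\begin{thm}[Embedding Theorem]\label{thm:emb}
For all $r,s,p$ as above there exists $C_0$ with the following property. Let $\Delta\ge2$ and $M:=404r\Delta$, and let $\alpha,\xi,\theta,\rho$ be positive numbers with $\alpha\le1/\Delta$, $\xi\le\alpha^{C_0}$, $\theta\le\xi$ and $\rho\le\theta^{C_0}$. Suppose $\cG$ has at least $\alpha^Mn^{rM}$ bases that are $(\alpha,\xi,\theta)$-versatile. If $H$ is an $r$-partite, $\rho$-separable hypergraph on $n$ vertices with $\Delta(H)\le\Delta$, then some bijection $V(H)\to V$ maps every edge of $H$ into an edge of $\cG$.
\end{thm}

We prove this in Section~\ref{sec:emb}, and verify its hypothesis for graphs and hypergraphs in Sections~\ref{sec:graph} and~\ref{sec:hyper}. The idea is to assign to each vertex of $H$ a cluster of some chain, and then to replace these clusters by single vertices, one at a time. The set of possible replacements always contains the cluster itself, and a typical cluster is unlikely to lie inside a small set. So there are linearly many choices at each step, although the chain has bounded size. The separator of $H$ is embedded using one fixed base, and the components use their own chains from that base. Property (V2) lets us continue until few vertices remain, and (V1) lets us absorb these.

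\subsection{Templates}

For the absorption we use the following graph.

\begin{lem}[Montgomery {\cite[Lemma 10.7]{Mo}}]\label{lem:temp}
For all large $m$ there is a bipartite graph of maximum degree at most $100$, with classes $A$ and $B\cup B'$, where $|A|=3m$, $|B|=|B'|=2m$ and $B\cap B'=\emptyset$, such that $A$ has a perfect matching to $B\cup B''$ for every $m$-set $B''\subseteq B'$.
\end{lem}

\subsection{Probability}

We use the inequalities of Chernoff and Azuma \cite{JLR}, and the counting form of a theorem of Erd\H{o}s \cite{Er}. An \emph{$m$-box} in $\cE\subseteq V^q$ is a sequence of $q$ elements of $V^m$ such that every choice of one entry from each lies in $\cE$.

\begin{lem}\label{lem:box}
Let $\nu_1,\dots,\nu_q$ be probability measures on $V$. If $\cE$ has measure $\kappa$ under $\prod\nu_i$, then its set of $m$-boxes has measure at least $\kappa^{m^q}$ under $\prod\nu_i^m$.
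\end{lem}
\begin{proof}
Replace the coordinates by $m$-tuples one at a time. By Jensen's inequality, each new measure is at least the $m$th power of the previous one.
\end{proof}

\section{Proof of the Embedding Theorem}\label{sec:emb}

Assume the hypotheses of Theorem~\ref{thm:emb}. Set $D:=101r\Delta$, so that $M=4D$, and set
\[
L:=p-r,\qquad\sigma_1:=\frac{\alpha^4}{s(D+p)},\qquad\sigma_2:=\frac{\alpha^2\theta^2}{s(D+p)},\qquad\ep:=\frac{\sigma_1^2}{1000rD^{2L+3}}.
\]
Since $\alpha\le1/\Delta\le\frac12$, each of $1/D,\sigma_1,\ep$ is at least $\alpha^{O(1)}$, and $\sigma_2\ge\theta^{O(1)}$, with constants depending only on $r,s,p$. So for large $C_0$,
\begin{equation}\label{eq:par}
\xi\le\frac{\alpha^2\ep^3}{10^5s^2},\qquad D\sigma_2\le\frac{\ep}{32},\qquad D^{L+3}\rho\le\frac{\ep\sigma_2}{32},\qquad\frac{2\rho}{\ep}\le\xi^2.
\end{equation}
Separability implies $n\ge1/\rho$. Thus we may also assume that $n$ is large in terms of $r,s,p$, and that $1/D,\ep,\sigma_2\ge n^{-1/10}$.

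We first describe all the sets from which we might have to choose a vertex.

\begin{defn}
A \emph{test at position} $i\in[p]$ is a family of at most $101\Delta$ sets, each consisting of $r-1$ symbols from $\{q_1,\dots,q_D\}\cup\{l\in[p]:0<|l-i|<r\}$. Let $\mathbf W=(W_1,\dots,W_p)$ be a sequence of clusters and let $Q\in V^D$. We \emph{evaluate} a member of the test by replacing each $q_h$ with the $h$th entry of $Q$, and each $l$ with an arbitrary entry of $W_l$. The \emph{candidate set} $\Gamma(\mathbf W,Q)$ consists of the vertices that form an edge of $\cG$ with every evaluation of every member.

Given weights, $Q$ is \emph{$\sigma$-poor} for the test if $\Gamma(\mathbf W,Q)$ contains all entries of $W_i$ but $\mu_i(\Gamma(\mathbf W,Q))<\sigma$. We call $\mathbf W$ \emph{$\sigma$-reliable} if every test has fewer than $\sigma^{2D}n^D$ tuples that are $\sigma$-poor.
\end{defn}

The total number $N_0$ of tests is at most $p(D+p)^D$, and so $2N_0<(D+p)^{2D}$. The next lemma is a form of dependent random choice; the quantity $\omega$ in its proof is modeled on the defect of \cite{L2}.

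\begin{lem}[Connecting Lemma]\label{lem:con}
There is a versatile base $W$ with the following property. If $\tau>0$ and $\ext(W;\lambda_1,\dots,\lambda_r)\ge\tau^M$, then $W$ extends to a chain $(W_1,\dots,W_p)$ that is $\sigma$-reliable for these weights whenever $0<\sigma\le(\alpha\tau)^2/(D+p)$.
\end{lem}
\begin{proof}
For a test at position $i$, let $Q\in V^D$ be uniformly random and put
\[
\omega(\mathbf W):=\E_Q\Big[\one\big[W_i\subseteq\Gamma(\mathbf W,Q)\big]\,\mu_i\big(\Gamma(\mathbf W,Q)\big)^{-M}\Big],
\]
where $0\cdot\infty=0$. The candidate set does not depend on $W_i$, and the clusters inside a set $\Gamma$ have measure $\mu_i(\Gamma)^M$. So whatever the other clusters are,
\begin{equation}\label{eq:drc}
\int\omega(\mathbf W)\,d\mu_i^M(W_i)\le1.
\end{equation}

Let $\Omega_1$ be the sum of $\omega$ over the tests at positions at most $r$, and $\Omega_2$ the sum over the other tests. Then $\Omega_1$ involves only positions below $2r$, where the weight is always $\mu$. By \eqref{eq:drc}, its mean is at most $N_0$. So we can fix a versatile base $W$, independent of the $\lambda_i$, such that the mean of $\Omega_1$ given $(W_1,\dots,W_r)=W$ is at most $N_0\alpha^{-M}$.

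By \eqref{eq:drc} again, the integral of $\Omega_1+\Omega_2$ over $(W_{r+1},\dots,W_p)$ is at most $2N_0\alpha^{-M}$. Hence some chain extending $W$ has $\Omega_1+\Omega_2\le2N_0(\alpha\tau)^{-4D}$, which is less than $\sigma^{-2D}$ for each $\sigma$ in the stated range. For this chain and any test, the proportion of $\sigma$-poor tuples is at most $\sigma^M\omega<\sigma^{2D}$.
\end{proof}

Fix this base $W$ and its set $\cB$. By (V1) with $\nu=\mu$, it extends to a chain that is both $\sigma_1$-reliable and $\sigma_2$-reliable. In particular, both bounds hold for all tests that involve only positions in $[r]$, and these tests depend only on $W$.

As in \cite{CDK}, our reservoir has to respect only polynomially many sets.

\begin{lem}[Reservoir Lemma]\label{lem:res}
There exists $R\subseteq V$ with $|R|\le\ep n/2$ such that $|\Gamma\cap R|\ge\ep\sigma_2n/8$ for every candidate set $\Gamma$ with $|\Gamma|\ge\sigma_2n$.
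\end{lem}
\begin{proof}
Put each vertex in $R$ independently with probability $\ep/4$. Then $|R|\le\ep n/2$ with probability at least $\frac12$. There are at most $N_0n^{pM+D}$ candidate sets. By Chernoff's bound, each fails with probability at most $\exp(-\ep\sigma_2n/32)\le\exp(-n^{4/5}/32)$. As $D\le n^{1/10}$, these probabilities sum to less than $\frac12$.
\end{proof}

The last lemma tells us which $f$ to use in (V2). Write $x(U):=(x_v(U))_{v\in V}$, and give $\mathbb R^V$ the inner product $\langle y,z\rangle:=\frac1n\sum_vy_vz_v$ and the corresponding norm.

\begin{lem}[Cover Lemma]\label{lem:cover}
Let $U_0,U\subseteq V$ be nonempty, and write $y(U'):=x(U')-x(U_0)$. There exists $f:U\to[-1,1]$ such that, if $P\subseteq U$ satisfies $0<\zeta:=|P|/|U|\le\frac1{2s}$ and $\avg_Pf\ge\avg_Uf-10\xi$, then
\[
\|y(U\setminus P)\|^2\le\|y(U)\|^2+40s\xi\zeta\|y(U)\|+5s^2\zeta^2.
\]
\end{lem}
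\begin{proof}
Let $y:=y(U)$ and $z:=x(U\setminus P)-x(U)$. Let $u\in U^{s-1}$ be uniformly random, and put $\Phi(u):=\frac1n\sum_vy_v\one[(v,u)\in\cB]$. Then $|\Phi|\le\|y\|\le1$. If $y=0$ set $f:=0$; otherwise set
\[
f(w):=\frac1{(s-1)\|y\|}\sum_{i=1}^{s-1}\E[\Phi\mid u_i=w].
\]
Let $A$ be the event that no entry of $u$ is in $P$. Then $\Pr(A)\ge1-s\zeta\ge\frac12$, and every coordinate of $z$ has absolute value at most $s\zeta$. The difference $\one_A-1+\sum_i\one[u_i\in P]$ is nonnegative and has mean at most $s^2\zeta^2/2$. Since $|\Phi-\E\Phi|\le2$,
\[
\E[(\Phi-\E\Phi)\one_A]\le\zeta(s-1)\|y\|(\avg_Uf-\avg_Pf)+s^2\zeta^2\le10s\xi\zeta\|y\|+s^2\zeta^2.
\]
Thus $\langle y,z\rangle=\E[\Phi-\E\Phi\mid A]\le20s\xi\zeta\|y\|+2s^2\zeta^2$. Now expand $\|y+z\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:emb}]
Fix an $r$-coloring of $H$, a set $X$ witnessing separability, and a reservoir $R$ from Lemma~\ref{lem:res}.

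\medskip\noindent\textbf{Step 1: Modifying $H$.}
Let $Y$ be a union of components of $H-X$ with $\sigma_1n/8\le|Y|\le\sigma_1n/4$. At most $D^{L+3}\rho n\le\sigma_1n/16$ vertices are within distance $L+2$ of $X$. So, after renaming colors, $Y$ has at least $\sigma_1n/(16r)$ vertices of color $r$ at distance more than $L+2$ from $X$. Set $m:=\lfloor\sigma_1n/(64r)\rfloor$ and $t:=\lceil\ep n\rceil\le m$. Choose $3m+t$ of these vertices and call them \emph{buffers}. No edge contains two buffers.

Take the graph of Lemma~\ref{lem:temp}, delete $m-t$ vertices of $B'$, and identify what remains of $B\cup B'$ with the buffers. Call the $m+t$ buffers in $B'$ \emph{flexible}, and call the vertices of $A$ \emph{proxies}. Then
\begin{equation}\label{eq:match}
\text{if any $t$ flexible buffers are removed, the other buffers can be matched to the proxies.}
\end{equation}
Add the proxies to $H$ as new vertices of color $r$. Whenever a proxy $a$ is adjacent to a buffer $u$ in the template, add the edge $e-u+a$ for each edge $e$ of $H$ containing $u$. Now every vertex lies in at most $101\Delta$ edges and has fewer than $D$ neighbors. Greedily choose $g\ge m/D^{2L+3}$ flexible buffers at pairwise distance more than $2L+2$, and call them \emph{ghosts}. Delete all other buffers, together with their edges, to obtain $H^*$.

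We will embed the $n-t$ vertices of $H^*$ that are not ghosts. The \emph{core} consists of the proxies and the vertices of $X\cup Y$ that remain in $H^*$. Ghosts are still at distance more than $L+2$ from $X$, since the part of a path that starts at its last proxy or ghost corresponds to a path of $H$ starting at a buffer.

\medskip\noindent\textbf{Step 2: Assigning positions.}
A \emph{region} is either the ball of radius $L+1$ around a ghost, or a component of $H-X$ outside $Y$. The regions are disjoint, and the balls lie in the core. (Redirecting an embedding inside small balls is an idea from \cite{ABET}.) Give a vertex $w$ in the ball around $u$ the \emph{level} $\max\{0,L-\operatorname{dist}(w,u)\}$. Give a vertex $w$ outside the core the level $\min\{L,\max\{0,\operatorname{dist}(w,X)-2\}\}$. All other vertices have level $0$. The levels of neighbors differ by at most $1$.

The \emph{position} of a vertex of level $h$ is the element of $\{h+1,\dots,h+r\}$ congruent to its color modulo $r$. Thus the ghosts are the only core vertices at position $p$. The vertices of an edge $e$ have distinct positions in some set $\{h+1,\dots,h+r+1\}$, and they do not use both $h+1$ and $h+r+1$. So these positions lie in an interval of $r$ consecutive elements of $[p]$; let $I(e)$ be the first such interval.

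Fix an order of the vertices that lists the balls one after another, then the rest of the core, and then the other regions one after another. Put each ghost last in its ball. We define the embedding $\varphi$ in this order, skipping the ghosts. When we reach a region we choose for it weights and a chain extending $W$, as described in Steps 4 and 5.

An edge with a vertex of positive level lies inside a region, and uses the chain of that region. Any other edge has $I(e)=[r]$, and uses $W$. Call a vertex \emph{basic} if it and all its neighbors have level $0$. A vertex that is not basic lies in a region together with all its neighbors.

\medskip\noindent\textbf{Step 3: The embedding rule.}
For an edge $e$ and $l\in I(e)$, the \emph{list} of $e$ at $l$ is $\{\varphi(w)\}$ if $e$ has an embedded vertex $w$ at position $l$, and is $W_l$ otherwise. We maintain the following property:
\begin{equation}\label{eq:inv}
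\text{for each edge $e$, every choice of one vertex from each of its $r$ lists is an edge of $\cG$.}
\end{equation}
By the definition of a chain, this holds before any vertex of $e$ is embedded.

Each vertex $w$, at position $i$ say, defines a test at $i$ with one member for each edge $e\ni w$. For each $l\in I(e)\setminus\{i\}$, this member contains $q_h$ if the $h$th earlier neighbor of $w$ lies in $e$ and has position $l$; if there is no such neighbor, it contains $l$. Put $\sigma_w:=\sigma_1$ if $w$ is in the core, and $\sigma_w:=\sigma_2$ otherwise. Call a $j$-tuple \emph{safe} for $w$ if the proportion of its extensions in $V^D$ that are $\sigma_w$-poor for this test is less than $\sigma_w^{2(D-j)}$. We also maintain:
\begin{equation}\label{eq:safe}
\text{until $w$ is reached, the sequence of images of its embedded neighbors is safe for $w$.}
\end{equation}
This way of avoiding poor tuples comes from Fox and Sudakov \cite{FS}.

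The test of a basic vertex depends only on $W$. For any other vertex $w$, the chain is chosen before any neighbor of $w$ is embedded, and it will be $\sigma_w$-reliable. In both cases the empty tuple is safe. By averaging, a safe tuple of length less than $D$ has fewer than $\sigma_w^2n$ unsafe extensions by one vertex. So \eqref{eq:safe} forbids at most $D\sigma_1^2n$ images for a core vertex. Since the core comes first, it forbids at most $D\sigma_2^2n$ images for any other vertex.

Suppose we reach $w$, at position $i$. Its candidate set $\Gamma_w$ is now determined, and by \eqref{eq:inv} it contains all entries of $W_i$. The test does not use the remaining entries of $Q$, so either all extensions of the current tuple are poor or none is. By \eqref{eq:safe}, none is. Therefore
\begin{equation}\label{eq:cand}
\mu_i(\Gamma_w)\ge\sigma_w.
\end{equation}
This holds for ghosts as well. Any choice of $\varphi(w)\in\Gamma_w$ preserves \eqref{eq:inv}. We always choose an unused vertex of $\Gamma_w$ that is not forbidden by \eqref{eq:safe}.

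\medskip\noindent\textbf{Step 4: The core.}
We embed the core in $V\setminus R$. Each core vertex $w$ that is not a ghost has $|\Gamma_w|\ge\sigma_1n$ by \eqref{eq:cand}, while at most $|X|+|Y|+|R|+D\sigma_1^2n<\sigma_1n$ vertices are excluded. So a choice exists.

It remains to specify the chains for the balls. When we reach the ball around a ghost $u$, let $n(v)$ be the number of earlier ghosts whose candidate sets contain $v$. Let $\nu$ be the probability measure with $\nu(v)$ proportional to $2^{-n(v)}$. By (V1) and Lemma~\ref{lem:con}, we can choose a $\sigma_1$-reliable chain for the weights $\mu,\dots,\mu,\nu$. Then \eqref{eq:cand} gives $\nu(\Gamma_u)\ge\sigma_1$. So each ghost multiplies $\sum_v2^{-n(v)}$ by at most $1-\sigma_1/2$. At the end this sum is at most $n2^{-g\sigma_1/2}$, and $g\sigma_1/2\ge3\ep n\ge t+\log_2n$. Hence
\begin{equation}\label{eq:abs}
\text{every vertex of $V$ lies in $\Gamma_u$ for at least $t$ ghosts $u$.}
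\end{equation}

\medskip\noindent\textbf{Step 5: The other regions.}
Let $U$ be the current set of unused vertices outside $R$, and let $U_0$ be this set at the end of Step 4. Since only $n-t$ vertices are embedded, we always have $|U|\ge t-|R|\ge\ep n/2\ge\xi n$. Define $y$ as in Lemma~\ref{lem:cover}. We show by induction that at the start of each region
\begin{equation}\label{eq:pot}
\|y(U)\|\le\eta:=100s\xi/\ep.
\end{equation}
Initially $y(U)=0$. Suppose \eqref{eq:pot} has held so far. Since $|V\setminus U_0|\le\sigma_1n$, we have $|x_v(U_0)-x_v(V)|\le s\sigma_1\le\alpha/2$ for all $v$. So every spoiled vertex $v$ has $y(U)_v>\alpha/2$. By \eqref{eq:par}, there are at most $4\eta^2n/\alpha^2\le\xi\ep n/2\le\xi|U|$ of them.

Call a vertex of the region \emph{deep} if its position exceeds $p-r$. Let $c_i$ be the proportion of the deep vertices that have color $i$; if there are no deep vertices, let $c_i:=1/r$. Apply (V2) to the function $f$ of Lemma~\ref{lem:cover} to obtain $T_1,\dots,T_r\subseteq U$. By Lemma~\ref{lem:con}, we can choose a $\sigma_2$-reliable chain for the weights $\mu_{T_1},\dots,\mu_{T_r}$.

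We embed each deep vertex $w$ of color $i$ in $T_i$. This is possible because $|\Gamma_w\cap T_i|\ge\sigma_2n$ by \eqref{eq:cand}, while at most $\rho n+D\sigma_2^2n<\sigma_2n$ vertices of $T_i$ are excluded. We embed each other vertex $w$ of the region in $R$. By \eqref{eq:cand} and Lemma~\ref{lem:res}, $|\Gamma_w\cap R|\ge\ep\sigma_2n/8$. Only vertices within distance $L+1$ of $X$ are ever embedded in $R$. So by \eqref{eq:par}, at most $D^{L+3}\rho n+D\sigma_2^2n\le\ep\sigma_2n/16$ vertices of $R$ are excluded, and again a choice exists.

Let $P$ be the image of the deep vertices, so that $U$ is replaced by $U\setminus P$. If $P\ne\emptyset$, then $\avg_Pf\ge\sum_ic_i\min_{T_i}f\ge\avg_Uf-10\xi$ and $\zeta=|P|/|U|\le2\rho/\ep\le\xi^2$. Thus Lemma~\ref{lem:cover} applies. The values of $\zeta$ for all regions so far sum to at most $2/\ep$, and so
\[
\|y(U\setminus P)\|^2\le\frac2\ep\left(40s\xi\eta+5s^2\xi^2\right)\le\eta^2.
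\]
This completes the induction.

\medskip\noindent\textbf{Step 6: Absorption.}
Exactly $t$ vertices of $V$ are now unused. By \eqref{eq:abs} we can assign to them distinct ghosts whose candidate sets contain them. Map these $t$ ghosts to the corresponding vertices. By \eqref{eq:match}, match the remaining buffers to the proxies, and map each of them to the image of its proxy. Keep $\varphi$ on all other vertices of $H$. The result is a bijection $V(H)\to V$. An edge containing one of the $t$ chosen ghosts is mapped into an edge of $\cG$ by the definition of the candidate set. Every other edge of $H$ has the same image as a fully embedded edge of $H^*$, and so we are done by \eqref{eq:inv}.
\end{proof}

\section{Graph case}\label{sec:graph}

In this section we prove Theorem~\ref{thm:graph}. Let $G$ be as in that theorem, with vertex set $V$, and note that $\g<1/r$. Implicit constants depend only on $r$.

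A \emph{pattern} is a graph $F$ with a probability measure $\nu_a$ on $V$ for each vertex $a$. Choose an $m$-tuple $A_a$ according to $\nu_a^m$, independently for all $a$. These tuples form an \emph{$m$-blow-up} of $F$ if, for every edge $ab$, all entries of $A_a$ are adjacent in $G$ to all entries of $A_b$. Let $h_m(F)$ be the probability of this event; it is nonincreasing in $m$. The following counting lemma, in the spirit of the Chv\'atal--Szemer\'edi form of the Erd\H{o}s--Stone Theorem \cite{CS}, is responsible for the exponent $C\Delta$.

\begin{lem}[Extension Lemma]\label{lem:ext}
Let $a$ be a vertex of a pattern $F$ whose set $J$ of neighbors has $|J|\le r$. Suppose $\nu_a(V\setminus N_G(v))\le(1-\g)/|J|$ whenever $b\in J$ and $\nu_b(v)>0$. Then
\[
h_m(F)\ge(8^{-r}\g)^{m^2}h_{2m}(F-a).
\]
\end{lem}
\begin{proof}
We may assume that $J\neq\emptyset$ and $h_{2m}(F-a)>0$. Let $(A_b)$ be random, conditioned on being a $2m$-blow-up of $F-a$, and choose $v$ independently according to $\nu_a$. For $b\in J$, let $\pi_b$ be the proportion of entries of $A_b$ that are not adjacent to $v$. Let $E_b$ be the event that $\pi_c\le\frac12$ for all $c\in J-b$. By considering the largest $\pi_b$ we see that
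\[
1-\sum_{b\in J}\pi_b\le\sum_{b\in J}(1-\pi_b)\one_{E_b}.
\]
The left side has mean at least $\g$. So $\E[(1-\pi_b)\one_{E_b}]\ge\g/r$ for some $b$.

Condition on $v$ and on all tuples except $A_b$. This determines $E_b$, and the entries of $A_b$ are then independent and identically distributed. So by Jensen's inequality, with probability at least $(\g/r)^m$ the event $E_b$ holds and $v$ is adjacent to the first $m$ entries of $A_b$. The distribution is unchanged if we permute the entries of each other $A_c$ at random, and $\binom{2m}m\le4^m$. Thus, with probability at least $(\g/r)^m4^{-rm}\ge(8^{-r}\g)^m$, the vertex $v$ is adjacent to the first $m$ entries of $A_c$ for every $c\in J$. By Jensen's inequality again, $m$ independent choices of $v$ all have this property with probability at least $(8^{-r}\g)^{m^2}$.
\end{proof}

The hypothesis on $\nu_a$ always holds when $\nu_a=\mu$, because $\frac1r-\g\le\frac{1-\g}r$.

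Here and in the next section we use the following observation. If $e_1,e_2,\dots$ are ordered edges of an $r$-graph and consecutive ones differ in at most one coordinate, then their concatenation is a walk. Indeed, any $r$ consecutive terms are the entries of one of the $e_j$.

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
We apply Theorem~\ref{thm:emb} to $\cG:=K_r(G)$, with $s:=2$, $p:=r\big(3+\binom{r+1}2\big)$ and $\cB:=\{(v,u):u\notin N_G(v)\}$. Put $m:=2^{r^2}pM$.

First we find the bases. Give each vertex of $K_r$ the measure $\mu$. By $r$ applications of Lemma~\ref{lem:ext}, $\tau:=\frac12h_{M+m}(K_r)\ge\g^{O(M^2)}$. So at least $\tau n^{rM}$ sequences $W=(W_1,\dots,W_r)$ of clusters have the following property: adding $m$ random entries to each cluster gives a blow-up of $K_r$ with probability at least $\tau$. Fix such a $W$; it is a base. Let $B_i$ be the set of common neighbors of all entries of all $W_j$ with $j\ne i$. Then $\mu(B_i)^M\ge\mu(B_i)^m\ge\tau$. Let $F_0$ be the clique on $b_1,\dots,b_r$, where $b_i$ has the uniform probability measure on $B_i$. Then $h_m(F_0)\ge\tau$.

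Next we build a pattern $F$. Start with $F_0$ and a disjoint \emph{end clique}, specified below, whose vertices are $z_1,\dots,z_r$ and possibly one more vertex $z_0$. We transform the ordered clique $(b_1,\dots,b_r)$ into $(z_1,\dots,z_r)$ in rounds $i=1,\dots,r$. In round $i$, for each $j=i+1,\dots,r$ in turn, add a new vertex with measure $\mu$. Join it to $z_i$ and to all entries of the current clique except the $j$th, and let it replace the $j$th entry. At the end of the round, $z_i$ is adjacent to all entries other than the $i$th, and we let it replace the $i$th entry.

Append one last ordered clique: $(z_1,\dots,z_{r-1},z_0)$ if $z_0$ is present, and $(z_1,\dots,z_r)$ otherwise. The concatenation of all these cliques is a walk with $p-r$ terms in $K_r(F)$. Given a $pM$-blow-up of $F$, assign to each term of this walk its own block of $M$ entries from the corresponding tuple. These clusters extend $W$ to a chain.

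The pattern $F$ has at most $r^2$ vertices outside $F_0$. Provided the vertices of the end clique can be added to $F_0$ one at a time by Lemma~\ref{lem:ext}, we therefore have $h_{pM}(F)\ge(8^{-r}\g)^{m^2}\tau$. Choose $\alpha=\g^{O(\Delta)}$ such that
\[
\alpha\le\min\Big\{\frac\g2,\frac1\Delta\Big\}\quad\text{and}\quad\alpha^M\le(8^{-r}\g)^{m^2}\tau^{p+1},
\]
and set $\xi:=\alpha^{C_0}$ and $\theta:=\alpha\xi^{2p}$. We claim that $W$ is $(\alpha,\xi,\theta)$-versatile.

For (V1), give $z_0$ the measure $\nu$ and add it first. Give $z_1,\dots,z_r$ the measure $\mu$. Lemma~\ref{lem:ext} applies at every step. Passing from the uniform measure on $B_i$ to $\mu$ retains at least a factor $\tau$ for each occurrence of $b_i$ in the walk. So $\ext(W;\mu,\dots,\mu,\nu)\ge\tau^ph_{pM}(F)\ge\alpha^M$.

For (V2), let $U,f,c_1,\dots,c_r$ be given. Since the vertices of the end clique can be added in any order, we may assume that $c_1\ge\dots\ge c_r$. List $U$ in nonincreasing order of $f$. Let $T_i$ consist of the unspoiled vertices among the first $\lceil(\frac{i-1}r+2\xi)|U|\rceil$. Then
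\[
|T_i|\ge\Big(\frac{i-1}r+\xi\Big)|U|\ge\xi^2n.
\]
For $0<a\le1$, let $\psi(a)$ be the value of $f$ at the $\lceil a|U|\rceil$th vertex, and let $\psi(a):=-1$ for $a>1$. Since $\psi$ is nonincreasing, Chebyshev's sum inequality gives
\[
\sum_ic_i\min_{T_i}f\ge\frac1r\sum_i\psi\Big(\frac{i-1}r+2\xi\Big)\ge\int_{2\xi}^{1+2\xi}\psi\ge\avg_Uf-4\xi.
\]
Omit $z_0$, and give $z_i$ the uniform probability measure on $T_i$. An unspoiled vertex has at most $(\frac1r-\frac\g2)|U|\le\frac{1-\g}r|U|$ nonneighbors in $U$, and for $i\ge2$ this is at most $\frac{1-\g}{i-1}|T_i|$. So Lemma~\ref{lem:ext} applies to $z_1,\dots,z_r$ in this order. Passing to $\mu$ or $\mu_{T_i}$ retains at least a factor $\xi^{2M}$ for each occurrence of $z_i$. Thus $\ext(W;\mu_{T_1},\dots,\mu_{T_r})\ge\alpha^M\xi^{2pM}=\theta^M$.

This proves the claim. Since $\tau\ge\alpha^M$, Theorem~\ref{thm:emb} applies with $\rho:=\theta^{C_0}=\g^{O(\Delta)}$.
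\end{proof}

\section{Hypergraph case}\label{sec:hyper}

In this section we prove Theorem~\ref{thm:hyper}. We need one lemma about reordering edges. Say that an ordered edge of an $r$-graph is \emph{reachable} from another if they are joined by a sequence of ordered edges in which consecutive terms differ in at most one coordinate.

\begin{lem}\label{lem:rot}
Let $e$ be an ordered edge in a tight component that has a closed walk of length $1$ modulo $r$. Then every edge $e'$ of this component has $r$ orderings, all reachable from $e$, in which each vertex of $e'$ occupies each coordinate exactly once.
\end{lem}
\begin{proof}
Reachability partitions the ordered edges of the component into classes, and permutations of the coordinates permute these classes. Each class contains an ordering of every edge, so this action is transitive. Follow the closed walk once around, always replacing the oldest vertex of the current ordered edge. We return to the first edge with its coordinates shifted cyclically by one. So some class is fixed by an $r$-cycle, and by conjugation every class is. Apply the powers of this $r$-cycle to an ordering of $e'$ in the class of $e$.
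\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $V:=V(G)$ and $\cG:=K_r(G)$. Choose $s$ large in terms of $d,k,r,\delta,\g$, and take $\cF$ from Definition~\ref{def:frame} for $\g/2$. Set $p:=r((2s)^r+1)$. Implicit constants may depend on all these parameters, but not on $\Delta$ or $n$. Since $H$ is $\beta$-separable, $n\ge\exp(\Delta^C)$, where $C$ is chosen last.

Call $S\in V^s$ \emph{good} if its entries are distinct and $\delta_d(G[S])\ge(\delta+\frac\g2)\binom{s-d}{k-d}$. In this case write $\cF(S):=\cF(G[S])$. If at most $r+1$ entries of $S$ are prescribed distinct vertices, and the others are chosen independently and uniformly, then
\begin{equation}\label{eq:good}
\Pr(S\text{ is not good})\le s^{-r-3}.
\end{equation}
To see this, condition on the entries in some $d$ coordinates, and assume they are distinct. Count the $(k-d)$-sets of the remaining random coordinates whose entries complete them to an edge. This count has mean at least $(\delta+\frac34\g)\binom{s-d}{k-d}$, and changing one entry changes it by at most $\binom{s-d-1}{k-d-1}$. So Azuma's inequality bounds the left side of \eqref{eq:good} by $s^de^{-cs}+s^2/n$, where $c=c(k,\g)>0$.

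\medskip\noindent\textbf{The bases.}
Put $\kappa:=s^{-r}/4$. Call $S\in V^s$ \emph{rooted} if it is good and its first $r$ entries form an edge of $\cF(S)$. By \eqref{eq:good} and symmetry, at least $2\kappa n^s$ tuples are rooted. Call $e\in V^r$ \emph{robust} if it is the beginning of at least $\kappa n^{s-r}$ rooted tuples. There are at least $\kappa n^r$ robust tuples, and each is an ordered edge of $\cG$.

Put $\tau:=\frac12\kappa^{(M+1)^r}$. For a sequence $W$ of $r$ clusters, let $\cE_W$ be the set of $e\in V^r$ such that adding the $i$th entry of $e$ to $W_i$, for every $i$, gives an $(M+1)$-box of robust tuples. By Lemma~\ref{lem:box}, at least $\tau n^{rM}$ sequences $W$ satisfy $|\cE_W|\ge\tau n^r$. Fix such a $W$; it is a base. Let $\cS$ be the set of rooted tuples that begin with a member of $\cE_W$. Then $|\cS|\ge\kappa\tau n^s$.

Say that $S=(v_1,\dots,v_s)$ and $S'=(v_1',\dots,v_s')$ are \emph{joined} if their $2s$ entries are distinct and $(v_1',\dots,v_i',v_{i+1},\dots,v_s)$ is good for all $0\le i\le s$. In this case, by (F4), $\cF(S)$ and $\cF(S')$ lie in one tight component of $\cG[S\cup S']$.

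Fix any $v\in V$. Choose $S\in\cS$ uniformly, and choose $S'$ uniformly subject to $v_1'=v$. Let $e$ consist of the first $r$ entries of $S$. The probability that $v$ occurs in $e$ is at most $r/(\kappa\tau n)$. Given $e$, the rest of $S$ is uniform on a set of density at least $\kappa$. So by \eqref{eq:good},
\[
\Pr(S\text{ and }S'\text{ are not joined})\le\frac{r}{\kappa\tau n}+\frac{(s+1)s^{-r-3}+4s^2/n}{\kappa}\le\frac1{4s}.
\]
Let $\cB$ be the set of $S'$ that are joined to fewer than half the members of $\cS$. By Markov's inequality,
\begin{equation}\label{eq:B}
x_v(V)\le\frac1{2s}\quad\text{for every }v\in V.
\end{equation}

\medskip\noindent\textbf{From walks to chains.}
Regard a joined pair $(S,S')$ with $S\in\cS$ as an element of $V^{2s}$. Suppose an ordered edge $e'$ is reachable in $\cG[S\cup S']$ from the first $r$ entries $e$ of $S$. Take a sequence of distinct ordered edges that witnesses this, and repeat its first term until it has exactly $(2s)^r$ terms. The concatenation is a walk with $p-r$ terms from $e$ to $e'$. Its \emph{type} is the sequence in $[2s]^{p-r}$ recording which coordinates of $(S,S')$ it visits.

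Now consider a set of such pairs whose walks all have the same type, and a $pM$-box in this set. Assign to each term of the type its own block of $M$ entries from the corresponding coordinate of the box. By the definition of $\cE_W$, these clusters extend $W$ to a chain. Thus Lemma~\ref{lem:box} gives:
\begin{equation}\label{eq:lift}
\text{pairs of one type, of measure $\kappa'$, yield chains of measure at least $(\kappa')^{(pM)^{2s}}$.}
\end{equation}
Here each cluster is weighted by the measure on the coordinate from which it is taken.

\medskip\noindent\textbf{Property (V1).}
Give the first coordinate of $S'$ the measure $\nu$, and give all other coordinates the measure $\mu$. By \eqref{eq:B}, the joined pairs $(S,S')$ with $S\in\cS$ have measure at least $\kappa\tau/4$. Consider one of them, and let $v$ be the first entry of $S'$. By (F2), $v$ lies in an edge of $\cF(S')$. Take a shortest sequence of edges of $\cG[S\cup S']$, with consecutive edges sharing $r-1$ vertices, from $e$ to an edge containing $v$. Its last two terms are $e''$ and $e''-w+v$, for some edge $e''$ and some $w\in e''$.

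The edge $e''$ and $\cF(S)$ lie in one tight component of $\cG[S\cup S']-v$. By (F3) and Lemma~\ref{lem:rot}, within this component we can reach from $e$ an ordering of $e''$ that has $w$ last. Replacing $w$ by $v$, we get a walk in which $v$ occurs only as the last term.

There are at most $(2s)^p$ types, and $M=O(\Delta)$. So \eqref{eq:lift} gives $\ext(W;\mu,\dots,\mu,\nu)\ge\exp(-\Delta^{O(1)})$. Hence (V1) holds for some $\alpha=\exp(-\Delta^{O(1)})$, which we choose with $\alpha\le\min\{\tau,\frac1\Delta,\frac1{2s}\}$. Set $\xi:=\alpha^{C_0}$.

\medskip\noindent\textbf{Property (V2).}
Let $U,f,c_1,\dots,c_r$ be given. Let $A$ consist of $\lceil2\xi|U|\rceil$ vertices of $U$ with the largest values of $f$. Put $a:=\min_Af$ and $\psi:=\max\{a-f,0\}$. Then $0\le\psi\le2$, $f\ge a-\psi$, and $a-\avg_U\psi\ge\avg_Uf-4\xi$.

At least $\xi|U|$ vertices $v\in A$ are unspoiled. Each of them has $\psi(v)=0$, and $x_v(U)\le1/s$ by \eqref{eq:B}. For such a $v$, choose $S'\in U^s\setminus\cB$ uniformly subject to having first entry $v$. Then
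\[
\E\,\avg_{S'}\psi\le\frac{s-1}{s}\cdot\frac{\avg_U\psi}{1-1/s}=\avg_U\psi.
\]
By Markov's inequality, $\avg_{S'}\psi\le\avg_U\psi+\xi$ with probability at least $\xi/3$. So at least $\xi^2|U|^s/6\ge\xi^{s+3}n^s$ tuples $S'\in U^s\setminus\cB$ satisfy $\avg_{S'}f\ge\avg_Uf-5\xi$. Each is joined to at least $\kappa\tau n^s/2$ members $S$ of $\cS$.

Consider one of these pairs. By (F2), some edge $e'$ of $\cF(S')$ has $\avg_{e'}f\ge\avg_{S'}f$. By averaging over the $r$ orderings in Lemma~\ref{lem:rot}, we find an ordering $(w_1,\dots,w_r)$ of $e'$ that is reachable from $e$ and satisfies $\sum_ic_if(w_i)\ge\avg_Uf-5\xi$.

Divide $[-1,1]$ into at most $3/\xi$ intervals of length at most $\xi$. A proportion at least $(2s)^{-p}(\xi/3)^r$ of our pairs agree both on the type of the walk and, for each $i$, on the interval containing $f(w_i)$. Let $T_i$ be the set of vertices of $U$ at which $f$ lies in the $i$th of these intervals. Then $\sum_ic_i\min_{T_i}f\ge\avg_Uf-6\xi$. The chains given by \eqref{eq:lift} have their last $r$ clusters inside $T_1,\dots,T_r$. Therefore (V2) holds for some $\theta=\exp(-\Delta^{O(1)})$ with $\theta\le\xi$.

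We have found at least $\tau n^{rM}\ge\alpha^Mn^{rM}$ versatile bases. So Theorem~\ref{thm:emb} applies with $\rho:=\theta^{C_0}\ge\exp(-\Delta^C)$. It maps every edge of $H$ into an $r$-clique of $G$, and hence onto an edge of $G$.
\end{proof}

\section{Conclusion}

We have shown that the Bandwidth Theorem extends to hypergraphs, and that for graphs it holds with $\beta=\g^{C\Delta}$. In both cases the Regularity and Blow-up Lemmas are replaced by a count of blow-ups of bounded size, and Theorem~\ref{thm:emb} loses only a polynomial in passing from this count to a spanning embedding. Our arguments need $\g>0$, so they do not address the exact degree condition of Conjecture~\ref{con:PS}. They also need $H$ to be $r$-partite, so unlike \cite{LS,WW} they treat blow-ups of cycles only when the number of parts is divisible by $r$.

In Theorem~\ref{thm:hyper} the dependence on $\g$ enters through the sample size $s$. For graphs we avoided sampling by using the Extension Lemma. This suggests the following question.

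\begin{problem}
For which $(d,k,r)$ can $\beta$ be taken to be polynomial in $\g$ in Theorem~\ref{thm:hyper}?
\end{problem}

Finally, a tight hamiltonian cycle in $K_r(J)$ whose length is $1$ modulo $r$ already satisfies (F1)--(F3). We used (F4) to keep all our chains in one tight component, and we do not know whether this can be avoided.

\begin{problem}
Suppose that for every $\g>0$ and all large $n$, the condition $\delta_d(G)\ge(\delta+\g)\binom{n-d}{k-d}$ forces a tight hamiltonian cycle in $K_r(G)$. Does the conclusion of Theorem~\ref{thm:hyper} hold for $\delta$?
\end{problem}

\end{document}
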